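\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Ham}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Soliton resolution for the inhomogeneous NLS]{Soliton resolution for the energy-critical inhomogeneous NLS with inverse-square potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the focusing energy-critical equation
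$$iu_t+\Delta u-\frac{a}{|x|^2}u+|x|^{-b}|u|^\alpha u=0,\qquad \alpha=\frac{4-2b}{N-2},$$
in $\R^N$, $N\ge3$. We prove the soliton resolution conjecture when $\alpha$ is below an absolute constant and $0<a+\frac{(N-2)^2}4\le\frac12$. Every radial solution which stays bounded in $\dot H^1$, global or not, decomposes continuously in time into rescaled ground states and a linear wave. The size of the solution is arbitrary. The range includes $N=3$, $a=0$ with $b$ near $2$, and $b=0$ in high dimensions. The main step is to show that non-radiative solutions are stationary.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the long-time behavior of solutions to the focusing inhomogeneous nonlinear Schr\"odinger equation with inverse-square potential (INLS$_a$)
\begin{equation}\label{INLS}
\begin{cases}
i\partial_tu-\mathcal L_au+|x|^{-b}|u|^\alpha u=0,\qquad x\in\R^N,\\
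u(0)=u_0\in\dot H^1_a(\R^N),
\end{cases}
\end{equation}
where $N\ge3$, $0\le b<2$, $\mathcal L_a=-\Delta+a|x|^{-2}$ and $a>-\frac{(N-2)^2}{4}$. By Hardy's inequality, $\|u\|_{\dot H^1_a}=\|\sqrt{\mathcal L_a}u\|_{L^2}$ is equivalent to the $\dot H^1$ norm. We work with the energy-critical power, and we set
$$\alpha=\frac{4-2b}{N-2},\qquad \nu=\sqrt{a+\tfrac{(N-2)^2}{4}}>0 .$$
The equation and its energy
$$\frac12\|u\|_{\dot H^1_a}^2-\frac1{\alpha+2}\int|x|^{-b}|u|^{\alpha+2}dx$$
are then invariant under the scaling $u\mapsto\lambda^{-\frac{N-2}2}u(t/\lambda^2,x/\lambda)$. The nonzero radial stationary solutions are the bubbles $e^{i\gamma}W_\lambda$, where $W_\lambda(x)=|x|^{-\frac{N-2}2}w(|x|/\lambda)$ and
\begin{equation}\label{w}
w(r)^\alpha=\frac{2(\alpha+2)\nu^2}{(r^{\alpha\nu/2}+r^{-\alpha\nu/2})^2}.
\end{equation}
The soliton resolution conjecture predicts that a radial solution which is bounded in $\dot H^1_a$ is asymptotically a sum of bubbles and a linear wave.

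Let us recall what is known. For energy-subcritical powers, Suzuki \cite{Su} solved the Cauchy problem, and Campos--Guzm\'an \cite{CG} obtained small data scattering and a dichotomy between global existence and blow-up below the ground state. For the energy-critical power with $a=b=0$, Kenig--Merle \cite{KM} described the radial dynamics below the energy of $W_1$. The non-radial scattering problem in dimension three was treated recently by Su--Zhao \cite{SZ}. Duyckaerts--Merle \cite{DM} studied the threshold, and Nakanishi--Roy \cite{NR} went slightly above it. Results below or at the threshold were obtained in \cite{KMVZZ,YZZ} for $a\ne0$ and in \cite{CHL,GM} for $b>0$. Special solutions with concentrating bubbles were constructed in \cite{OP,Je}.

Far above the threshold, much less is known. For subcritical equations, Tao \cite{Tao} and Liu--Soffer \cite{LS} split bounded solutions into a free wave and a compact or weakly localized part, but that part is not identified. Soliton resolution is known for some Schr\"odinger equations that are integrable or self-dual; see \cite{KKO} and the discussion in \cite{HJW}. It is also known for the radial energy-critical wave equation, by Duyckaerts--Kenig--Merle \cite{DKM1,DKM2} and Jendrej--Lawrie \cite{JL}. Those proofs use finite speed of propagation, together with channels of energy or a virial identity that controls $\partial_tu$. These tools are not available for \eqref{INLS}. To our knowledge, the conjecture has remained open for every choice of $(N,a,b)$.

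Our goal is to prove it in an explicit range of $a$ when $\alpha$ is small. By a solution we mean an energy-conserving solution in $C([0,T_+);\dot H^1_a)$, where $T_+$ is maximal (see Proposition \ref{LWP}). We write
$$\ell(t)=\sqrt{T_+-t}\quad\text{if }T_+<\infty,\qquad \ell(t)=\sqrt t\quad\text{if }T_+=\infty .$$

\begin{theorem}[Soliton resolution]\label{main}
There is an absolute constant $\alpha_0>0$ with the following property. Let $\alpha\le\alpha_0$ and $0<\nu^2\le\frac12$. Let $u$ be a radial solution of \eqref{INLS} with
$$\sup_{0\le t<T_+}\|u(t)\|_{\dot H^1_a}<\infty .$$
Then there exist an integer $J\ge0$, a function $u_+\in\dot H^1_a$, phases $\gamma_j(t)$ and scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\ell(t)$ such that
\begin{equation}\label{res}
\lim_{t\to T_+}\Big\|u(t)-e^{-it\mathcal L_a}u_+-\sum_{j=1}^Je^{i\gamma_j(t)}W_{\lambda_j(t)}\Big\|_{\dot H^1_a}=0 .
\end{equation}
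\end{theorem}

Here $\lambda\ll\lambda'$ means $\lambda/\lambda'\to0$ as $t\to T_+$. Both classical special cases of INLS$_a$ meet this range.

\begin{corollary}
Every radial solution which is bounded in $\dot H^1_a$ satisfies \eqref{res} in each of the following cases:
\begin{itemize}
\item[(i)] (no potential) $N=3$, $a=0$ and $2-\frac{\alpha_0}2\le b<2$;
\item[(ii)] (homogeneous nonlinearity) $b=0$, $N\ge2+\frac4{\alpha_0}$ and $0<\nu^2\le\frac12$.
\end{itemize}
\end{corollary}

Near the Hardy constant we can treat every power, up to any fixed multiple of the norm of the ground state.

\begin{theorem}[Arbitrary powers]\label{main2}
Let $N\ge3$, $0\le b<2$ and $K>0$. There is $\nu_0>0$ such that, if $\nu\le\nu_0$, then \eqref{res} holds for every radial solution with $\sup_t\|u(t)\|_{\dot H^1_a}\le K\|W_1\|_{\dot H^1_a}$.
\end{theorem}

\begin{remark}
No decay, finite mass or extra regularity of $u_0$ is assumed. The constant $\alpha_0$ comes from a compactness argument and is not explicit. We do not cover non-radial solutions or the case $a=b=0$, and we do not determine which values of $J$ occur.
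\end{remark}

As in \cite{DKM1}, we reduce the problem to the classification of non-radiative solutions. In the variable $v=r^{(N-2)/2}u$ the nonlinearity is $r^{-2}|v|^\alpha v$. For small $\alpha$ it is almost linear, however large $v$ may be. A suitably normalized sequence of non-radiative solutions therefore converges to a linear solution, typically of the form $v\approx c(t)r^{-\mu}+d(t)r^{\mu}$ near $r=0$. We show that the nonlinear dynamics at smaller scales survives in the limit as the boundary condition $\bar cd\ge0$. Its imaginary part expresses conservation of mass. Its sign comes from the virial identity and from the fact that radiating time frequencies are dominated by non-radiating ones. We then prove that this boundary condition forces $c$ and $d$ to be constant. The use of the time spectrum of limit trajectories goes back to Komech--Komech \cite{KK}.

The paper is organized as follows. Section \ref{S2} contains notation and basic identities. In Section \ref{S3} we extract the radiation, and in Section \ref{S4} we introduce non-radiative solutions. Section \ref{S5} is devoted to their linear limits. In Section \ref{S6} we prove a universal amplitude bound and the rigidity theorem. Theorems \ref{main} and \ref{main2} are proved in Section \ref{S7}.

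\section{Notation and Preliminaries}\label{S2}

\subsection{The radial equation}
Throughout, $0<\nu^2\le\frac12$. Put $r=|x|$, $y=\log r$ and $u=r^{-\frac{N-2}2}v$. Then \eqref{INLS} becomes
\begin{equation}\label{eq}
ir^2v_t+v_{yy}=G(v),\qquad G(z)=(\nu^2-A|z|^\alpha)z,
\end{equation}
with $A=1$. We allow any $A>0$, so that solutions may be multiplied by constants. Let $\G(z)=\nu^2|z|^2-\frac{2A}{\alpha+2}|z|^{\alpha+2}$. The real differential $G'(z)$ is symmetric, with eigenvalues $\nu^2-A|z|^\alpha$ and $\nu^2-(1+\alpha)A|z|^\alpha$. Hence $|G(z)|\le|G'(z)||z|$, and $G$ is $\frac12$-Lipschitz on the disc
\begin{equation}\label{disc}
(1+\alpha)A|z|^\alpha\le\nu^2+\tfrac12 .
\end{equation}

We write $L^2=L^2(r\,dr)$, with norm $\|\cdot\|_2$. The energy space is $\E=H^1(\R_y)$, with
$$\|v\|_\E^2=\int(|v_y|^2+\nu^2|v|^2)\,dy\ge2\nu\|v\|_\infty^2,\qquad E(v)=\frac12\int(|v_y|^2+\G(v))\,dy .$$
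Up to a constant factor, $\|v\|_\E=\|u\|_{\dot H^1_a}$. The linear flow is $S(t)=e^{-itH}$, where $H=r^{-2}(\nu^2-\partial_y^2)$ is the Friedrichs extension. It is unitary on $L^2$ and on $\E$. Primes on cutoff functions of $r$ denote $y$-derivatives, and $\delta_hv(t)=v(t+h)-v(t)$.

A \emph{weak solution} is a distributional solution of \eqref{eq} in $L^\infty_t\E$. Then $v_t\in L^\infty_t\E^*$, and interpolation gives
\begin{equation}\label{holder}
\|\delta_hv(t)\|_2\le C|h|^{1/2}.
\end{equation}
In particular, a bounded sequence of weak solutions has a subsequence converging locally uniformly in $r>0$ to a weak solution.

Weak solutions satisfy, in distributions,
\begin{gather}
\Im(\bar vv_y)=-\frac12\partial_t\int_0^r|v(t,s)|^2s\,ds,\label{mass}\\
\Omega:=r^2\Re(iv_t\bar v)=|v_y|^2+\Re(\bar vG(v))-\tfrac12\partial_y^2|v|^2 .\label{Omega}
\end{gather}
Let $\psi$ be smooth, constant near $r=0$ and $O(r^{-5})$ at infinity together with its $y$-derivatives. With $\phi(r)=-\int_r^\infty\psi(s)s\,ds$, the virial identity reads
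\begin{multline}\label{virial}
\frac{d^2}{dt^2}\int\phi|v|^2r\,dr=\int\Big[4(\psi+\psi')|v_y|^2+(4\nu^2\psi-2\psi''-\psi''')|v|^2\\
-\Big(4\psi+\frac{2\alpha}{\alpha+2}\psi'\Big)A|v|^{\alpha+2}\Big]dy .
\end{multline}
Away from $r=0$ these identities follow by mollification. The origin does not contribute, since the errors produced by a cutoff at $y=-k$ are controlled by the energy near $y=-k$.

\subsection{The half-plane}
On $\HH=\{(t,r):r>0\}$ let $\varrho(P,P')$ be the distance for the hyperbolic metric $\frac{dt^2}{4r^4}+\frac{dr^2}{r^2}$. Scalings and time translations are isometries, and they act transitively. With $P_0=(0,1)$ and $\varrho=\varrho(\cdot,P_0)$ we have $e^{\varrho}\sim(1+r^2+|t|)/r$. For $P=(t_P,r_P)$ set
$$Q_P=\{|t-t_P|\le r_P^2,\ \tfrac12r_P\le r\le r_P\},\qquad [f]_P^2=\frac1{|Q_P|}\iint_{Q_P}|f|^2\,dt\,dr .$$
If $ir^2z_t+z_{yy}=f$, interpolation between $H^1$ and $H^{-1}$ gives, for $0<h\le r_P^2$,
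\begin{equation}\label{half}
[\delta_hz]_P\lesssim\frac{\sqrt h}{r_P}\sup_{\varrho(P,P')\le C}\big([z]_{P'}+[z_y]_{P'}+[f]_{P'}\big).
\end{equation}
The Fourier transform in time is unitary, with $f(t)=(2\pi)^{-1/2}\int e^{-i\omega t}\hat f(\omega)d\omega$. Thus the radiating frequencies are $\omega>0$. We denote by $|D|$ the multiplier $|\omega|$.

\subsection{The Cauchy problem}
The following fact is recorded only to show that our theorems apply to every radial datum whose solution stays bounded. The proof is the usual energy method \cite{Ca,Su}.

\begin{proposition}\label{LWP}
For each $v_0\in\E$, equation \eqref{eq} has a unique maximal solution $v\in C([0,T_+);\E)$ with $v(0)=v_0$. It conserves the energy.
\end{proposition}

\begin{proof}
We use the bound $\sup_{\zeta\notin\R}\|r^{-1}(H-\zeta)^{-1}r^{-1}\|_{L^2\to L^2}<\infty$ from \cite{BPST}. By Kato smoothing, if $iz_t-Hz=f_1+f_2$ and $z(0)=0$, then
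$$\|z\|_{L^\infty_tL^2}+\|z/r\|_{L^2_tL^2}\lesssim\|rf_1\|_{L^2_tL^2}+\|f_2\|_{L^1_tL^2}.$$
By \eqref{holder}, this gives uniqueness whenever the nonlinearity has a small Lipschitz constant on the values taken near $r=0$. In particular, continuous solutions are unique.

Take $\delta$ small and a smooth $m(r)\ge|v_0(r)|+\delta/2$ which equals $\delta$ outside a compact subset of $(0,\infty)$. Multiply $|v|^{\alpha+2}$ in the energy by $\Theta(|v|/m)$, where $\Theta\in C_c^\infty(\R)$ equals $1$ on $[0,1]$. The new energy $\tilde E$ is coercive, and it is the sum of a uniformly convex functional and a weakly continuous one. Galerkin approximation gives a weak solution of the truncated equation with $\tilde E(v(t))\le\tilde E(v_0)$. Uniqueness and time reversal give equality, hence strong continuity. The truncation is therefore inactive for a short time.
\end{proof}

\section{The radiation term}\label{S3}

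In this section and in Lemma \ref{profile}, $v$ is a solution which is bounded in $\E$ on $[0,T_+)$, and $\alpha>0$ is arbitrary.

\begin{proposition}\label{ext}
There is a linear solution $v_L(t)=S(t)v_+$ such that $\eps=v-v_L$ satisfies, for every $c>0$,
\begin{equation}\label{exteq}
\lim_{t\to T_+}\Big(\|\eps(t)\|_{\E(r\ge c\ell(t))}+\|v_L(t)\|_{\E(r\le c\ell(t))}\Big)=0 .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Definition of $v_L$.} If $T_+<\infty$, then $v(t)$ has a weak limit at $T_+$ by \eqref{holder}, and we take this limit as $v_L(T_+)$. The assertion on $v_L$ follows by continuity.

Put $Y[v]=\partial_r(\sqrt r\,v)$, extended by zero to $r<0$. For $v$, $v_L$ or $\eps$, the function $Y$ is bounded in $L^2(\R)$, and
\begin{equation}\label{Y}
\|r^2(iY_t+Y_{rr})\|_{L^2((0,\infty),dr)}\le C .
\end{equation}
Let $T_+=\infty$. By \eqref{Y} and non-stationary phase, $\langle Y[v](t),e^{it\partial_r^2}\phi\rangle$ converges whenever the spatial Fourier transform of $\phi$ is in $C_c^\infty(0,\infty)$. The limit defines a function $Y_+\in L^2(\R)$ with positive frequencies. A linear solution has the form
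$$v_L=\int_0^\infty J_\nu(kr)e^{-ik^2t}g(k)k\,dk,\qquad \|v_L\|_\E=\|k^{3/2}g\|_{L^2(dk)} .$$
By the asymptotics of $J_\nu$, its $Y_+$ has Fourier transform $k^{3/2}g(k)$, up to a nonzero constant. We choose $v_L$ with the same $Y_+$ as $v$.

For $g\in C_c^\infty(0,\infty)$, the linear solution is bounded in $L^2$, and its energy in $\{r\le c't\}$ tends to zero for some $c'>0$. By density, the assertion on $v_L$ holds, and every linear solution tends to zero in $L^2(dy)$.

{\bf Step 2. Low frequencies.} Let $v^0=v_L$ if $T_+<\infty$, and $v^0=S(t)v(0)$ otherwise. Then
$$\frac d{dt}\|v-v^0\|_2^2=2\Im\int|v|^\alpha v\,\overline{v^0}\,dy\longrightarrow0\qquad(t\to T_+).$$
Indeed, if $T_+<\infty$ the integral converges to a real number, and otherwise $v^0\to0$ in $L^2(dy)$. Hence $\|v-v^0\|_2=o(\ell)$. Since $L^2\cap\E$ is dense in $\E$, for each $\eta>0$ we can write
\begin{equation}\label{low}
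\eps=\eps_1+\eps_2,\qquad\|\eps_1(t)\|_2=o(\ell(t)),\qquad\|\eps_2(t)\|_\E\le\eta .
\end{equation}
In particular $\int_{r\ge c\ell}|\eps|^2dy\to0$. It remains to estimate $Y=Y[\eps]$ on $r\ge R:=c\ell(t)$.

{\bf Step 3. High frequencies.} We use the decomposition of Enss \cite{En}. Let $\phi$ be a smooth unit vector of $L^2(\R)$ supported in $[R,\infty)$. Let $\psi(\xi)$ be smooth, with $\psi=0$ for $\xi\le1$ and $\psi=1$ for $\xi\ge2$. For $M\ge1$ put
$$\phi^\pm(s)=e^{is\partial_r^2}\psi(\mp iR\partial_r/M)\phi .$$
Let $\chi_R$ be a cutoff at scale $R$, equal to $0$ for $r\le R/4$ and to $1$ for $r\ge R/2$.

Rescale to $R=1$. For $\pm s\ge0$, integration by parts in the kernel shows that $\phi^\pm(s)$ is $O((1+M|s|)^{-2})$ in $H^1(\{2r\le1+M|s|\})$. Together with \eqref{Y}, this gives
$$\Big|\frac d{ds}\langle Y(t+s),\chi_R\phi^\pm(s)\rangle\Big|\lesssim(1+M|s|)^{-2}.$$
So each pairing varies by $O(1/M)$, and this bound is independent of $R$.

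The pairing with $\phi^+$ tends to zero as $t+s\to T_+$, by the choice of $v_L$. The pairing with $\phi^-$ at $s=-t$ tends to zero as $t\to T_+$, uniformly in $\phi$. Indeed, either $R\to\infty$ and $\chi_RY(0)\to0$, or $R\to0$ and the frequencies of $\phi^-$ tend to infinity. Finally, $\phi^0=\phi-\phi^+(0)-\phi^-(0)$ satisfies $\|\partial_r(\chi_R\phi^0)\|_{L^2(\R)}\lesssim M/R$. By \eqref{low}, its contribution is $o(1)+O(\eta)$. Thus
$$\limsup_{t\to T_+}\|Y(t)\|_{L^2(R,\infty)}\lesssim\eta+1/M,$$
and the proposition follows.
\end{proof}

\section{Non-radiative solutions}\label{S4}

We express the absence of radiation by a Caccioppoli inequality without boundary terms. Let $\Gamma_P$ be the image of $\Gamma=\{8r\ge\langle t\rangle^{1/2}\}$ under the scaling and translation taking $P_0$ to $P$.

\begin{definition}
A weak solution $v$ on $\R$ is \emph{non-radiative} if, for all $h>0$ and $P\in\HH$,
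\begin{equation}\label{C}
[\delta_hv_y]_P^2\le C_0\iint_{\Gamma_P}\Big(\frac r{r_P}\Big)^{5/4}\big(|\delta_hv|^2+|\delta_hG(v)|^2\big)\frac{dt\,dr}{r^3}.
\end{equation}
Here $C_0$ is the absolute constant given by the next proof.
\end{definition}

The part of $\Gamma$ where $r\sim R$ is covered by boundedly many boxes $Q_P$ with $\varrho(P)=\log R+O(1)$. So the integral in \eqref{C} is controlled as soon as the box averages of $\delta_hv$ and $\delta_hG(v)$ decay like $R^{-\beta}$ with $\beta>5/8$.

\begin{lemma}\label{profile}
Let $t_n\to T_+$ and $\lambda_n/\ell(t_n)\to0$. Then every locally uniform limit of $v_n(t,r)=v(t_n+\lambda_n^2t,\lambda_nr)$ is non-radiative.
\end{lemma}

\begin{proof}
Changing $(t_n,\lambda_n)$, we may take $P=P_0$. Let $v_{L,n}$ be the rescaled radiation. It tends to zero locally uniformly by \eqref{exteq}. Put
$$z=\delta_h(v_n-v_{L,n}),\qquad f=\delta_hG(v_n)-\nu^2\delta_hv_{L,n},\qquad Z=\sqrt r\,z .$$
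Then $iZ_t+Z_{rr}=F:=r^{-3/2}(f-z/4)$. For real $g(t,r)$, the momentum identity is
\begin{multline*}
\frac d{dt}\int g\Im(\bar ZZ_r)\,dr\\
=\int\Big[2g_r|Z_r|^2+g_t\Im(\bar ZZ_r)-\tfrac12g_{rrr}|Z|^2+\Re\big(\bar F(2gZ_r+g_rZ)\big)\Big]dr .
\end{multline*}
Take $g=\zeta^2\,(1-(1+r)^{-1/4})$, where $\zeta$ is a smooth nondecreasing function of $r/\langle t\rangle^{1/2}$, equal to $0$ below $\frac18$ and to $1$ above $\frac14$. On $\Gamma$,
$$g_r\gtrsim\zeta^2r^{-5/4},\quad g\le\zeta,\quad|g_t|\lesssim\zeta r^{-2},\quad|g_r|\lesssim r^{-1},\quad|g_{rrr}|\lesssim r^{-3}.$$
Integrating over $[s_1,s_2]\supset[-1,1]$ and applying Young's inequality, we get
$$[z_y]_{P_0}^2\lesssim\iint_{\Gamma\cap\{s_1\le t\le s_2\}}r^{-7/4}(|z|^2+|f|^2)\,dt\,dr+\sum_{j=1,2}\|z(s_j)\|_2\|z(s_j)\|_{\E(8r\ge\langle s_j\rangle^{1/2})}.$$
By \eqref{holder}, $\|z(t)\|_2+\|f(t)\|_2\le C\sqrt h$. Hence the part $r\ge R$ of the double integral is small uniformly in $n$, and we can pass to the limit in it. It remains to choose $s_1,s_2$ so that the boundary terms vanish.

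Let $s_1$ correspond to the original time $0$. If $T_+<\infty$, then $\lambda_n\to0$, and this term tends to zero by continuity of $\eps$ at $0$. If $T_+=\infty$, it is controlled by the energy of $\eps(0)$ and $\eps(h\lambda_n^2)$ in $\{8r\ge\sqrt{t_n}\}$. This tends to zero, by compactness if $\lambda_n$ is bounded and by \eqref{exteq} if $\lambda_n\to\infty$.

If $T_+=\infty$, let $s_2\to\infty$ for fixed $n$. If $T_+<\infty$, let $s_2$ correspond to the time $T_+-2h\lambda_n^2$. In both cases \eqref{exteq} applies.
\end{proof}

\begin{lemma}[Regularity]\label{reg}
Let $v$ be non-radiative.
\begin{itemize}
\item[(i)] $\eta(v):=\sup_P[r^2v_t]_P<\infty$, and $\sup_P[r^2v_{ty}]_P\lesssim(1+\sup|G'(v)|)\,\eta(v)$.
\item[(ii)] Suppose $|v|\le\mathfrak a$ and $|G'(v)|\le B$, where $B\ge1$, $\log\mathfrak a$ is $1$-Lipschitz and $\log B$ is $\frac1{20}$-Lipschitz on $\HH$. Then, with an absolute constant,
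$$[r^2v_t]_P+[r^2v_{ty}]_P+[v_y]_P+[v_{yy}]_P\lesssim B(P)^4\,\mathfrak a(P).$$
In particular, after rescaling $Q_P$ to $Q_{P_0}$, the $C^{1/2}$ norm of $v$ on the box is $\lesssim B(P)^4\mathfrak a(P)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{holder}, the bound $[\delta_hv]_P\lesssim(h/r_P^2)^s$ holds for all $h,P$ with $s=\frac12$. If it holds for some $s\ge\frac12$, then \eqref{C} gives the same bound for $\delta_hv_y$, and \eqref{half} gives $[\delta_h^2v]_P\lesssim(h/r_P^2)^{s+1/2}$. Using $2\delta_h=\delta_{2h}-\delta_h^2$, we improve $s$ to $\frac34$ and then to $1$. Dividing \eqref{C} by $h^2$, we obtain
\begin{equation}\label{Ct}
[v_{ty}]_{P_0}^2\lesssim\iint_\Gamma r^{-7/4}(1+|G'(v)|^2)|v_t|^2\,dt\,dr,
\end{equation}
and the analogous bound at every point. This proves (i).

(ii) Adding a small constant to $\mathfrak a$, we may assume that $X=\sup_P[r^2v_t]_P/(B^3\mathfrak a)(P)$ is finite. We estimate at $P_0$. Since $2-1-\frac4{20}>\frac58$, inequality \eqref{Ct} gives $[v_{ty}]_{P_0}\lesssim XB^4\mathfrak a$. By \eqref{eq}, $v_t$ is $O(B\mathfrak a)$ in $L^2_tH^{-2}_r(Q_{P_0})$. Interpolation on the interval $(\frac12,1)$ yields, for $0<\epsilon\le1$,
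$$[v_t]_{P_0}\lesssim\epsilon XB^4\mathfrak a+\epsilon^{-2}B\mathfrak a .$$
Taking $\epsilon$ to be a small multiple of $1/B$, we get $X\le X/2+C$. The equation gives the remaining bounds. Finally, $H^1_tH^1_r\subset C^{1/2}$.
\end{proof}

\section{Linear limits of non-radiative solutions}\label{S5}

\subsection{Two lemmas on time frequencies}
\begin{lemma}\label{volt}
Let $\omega>0$. Let $f,g_1,g_2\in L^2$ vanish for $r\ge1$ and satisfy $r^{-2}f_{yy}+\omega f=r^{-2}g_1+g_2$ on $r>0$. Then
$$\|f\|_2\le\|g_1\|_2+\omega^{-1/2}\|g_2\|_2 .$$
\end{lemma}

\begin{proof}
We have $f(r)=\int_r^1k(r,s)(s^{-2}g_1+g_2)(s)\,s\,ds$, where $k_{yy}+\omega r^2k=0$, with $k=0$ and $k_y=-1$ at $r=s$. Since $\partial_y(k_y^2+\omega r^2k^2)=2\omega r^2k^2$, we obtain
$$|k(r,s)|\le\log(s/r)\quad(r\le s),\qquad 2\omega\int_0^sk^2r\,dr\le1 .$$
For $g_1$, apply Young's convolution inequality in $y$, with $\int_0^\infty\tau e^{-\tau}d\tau=1$. For $g_2$, apply Minkowski's inequality.
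\end{proof}

\begin{lemma}\label{spec}
Let $\sigma=\mu^2$ be real, with $\mu\in[0,1)\cup i\R$. Let $z$ solve $ir^2z_t+z_{yy}=\sigma z$ on $\HH$, with $[z]_P\lesssim e^{C\varrho(P)}$. Then, for some distribution $\mathbf a$,
\begin{equation}\label{K}
\hat z(\omega,r)=\mathbf a(\omega)K_\mu(\sqrt{|\omega|}\,r)\qquad\text{on }\omega<0 .
\end{equation}
If moreover $[z]_P\lesssim r_P^{-7/4}\langle t_P/r_P^2\rangle^C$ for $r_P\ge1$, then $\hat z=0$ on $\omega>0$.
\end{lemma}

\begin{proof}
On $\omega\ne0$, $\hat z$ solves Bessel's equation in $r$. It is therefore a combination of two solutions, with distributions in $\omega$ as coefficients. Let $\varphi(\omega,r)$ be $K_\mu(\sqrt{|\omega|}r)$ if $\omega<0$, and either Hankel function of $\sqrt\omega\,r$ if $\omega>0$. For $\vartheta\in C_c^\infty(\R\setminus\{0\})$ put $\Phi=\int\vartheta(\omega)e^{i\omega t}\varphi\,d\omega$.

The Wronskian $\int(z_y\Phi-z\Phi_y)\,dt$ does not depend on $r$. Averaging it over $r\sim R$ and integrating by parts, we bound it by
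$$C\iint_{r\sim R}|z|\,(|\Phi|+|\Phi_r|)\,dt\,dr .$$
For negative frequencies this tends to zero as $R\to\infty$, by the exponential decay of $K_\mu$. For positive frequencies, $|\partial_\omega^j\varphi|+|\partial_\omega^j\varphi_r|\lesssim r^{j-1/2}$. By Plancherel's theorem, $\langle t/R\rangle^j(|\Phi|+|\Phi_r|)$ is bounded in $L^2(\{r\sim R\},dt\,dr)$ for every $j$. The Wronskian is then $O(R^{3/2-7/4})$, so it vanishes again.
\end{proof}

\subsection{Classification of the limits}
The next proposition is the core of the paper.

\begin{proposition}\label{limit}
Let $v_n$ be non-radiative solutions, with parameters $(\nu_n,A_n,\alpha_n)$, and let $\sigma\le\frac12$. Assume, uniformly in $n$, that:
\begin{itemize}
\item[(a)] $|v_n|\lesssim r+e^{3\varrho/4}$ and $|G_n'(v_n)|\lesssim e^{\varrho/20}$;
\item[(b)] the values of $v_n$ on $\{r\le\frac12\}$ satisfy \eqref{disc};
\item[(c)] $G_n(v_n)-\sigma v_n\to0$ and $\G_n(v_n)-\sigma|v_n|^2\to0$ locally uniformly;
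\item[(d)] if $\sigma>0$, then $[r^2\partial_tv_n]_P+[r^2\partial_t\partial_yv_n]_P\lesssim1$ for all $P$.
\end{itemize}
Then a subsequence converges, locally uniformly and in $H^1_{\rm loc}(\HH)$, to a function $v$ independent of $t$. If $v\not\equiv0$, then $\sigma\ge0$ and $v$ is a constant multiple of a positive function.
\end{proposition}

\begin{proof}
{\bf Step 1. The spectrum of the limit.} Lemma \ref{reg} and the Aubin--Lions lemma give the convergence. The limit solves $ir^2v_t+v_{yy}=\sigma v$ and inherits the bounds of Lemma \ref{reg}(ii). By (a), it satisfies \eqref{mass}.

For $0<h\le1\le r_P$, \eqref{half} gives $[\delta_hv_t]_P\lesssim r_P^{-3}e^{6\varrho(P)/5}$. Lemma \ref{spec}, applied to each $\delta_hv_t$, shows that $\hat v=0$ on $\omega>0$. Also, \eqref{K} holds for $v$. With $\mu=\sqrt\sigma$, the tempered distribution
$$q(t)=r^\mu(v_y-\mu v)+i\partial_t\int_0^rs^\mu v(t,s)\,s\,ds$$
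does not depend on $r$. Letting $r\to0$ and using $zK_\mu'(z)-\mu K_\mu(z)=-zK_{\mu+1}(z)$, we find
\begin{equation}\label{q}
\hat q=0\ \text{ on }\omega>0,\qquad\hat q=-\Gamma(1+\mu)\,2^\mu|\omega|^{-\mu/2}\,\mathbf a\ \text{ on }\omega<0 .
\end{equation}

{\bf Step 2. The boundary condition.} Fix a real $\theta\in C_c^\infty(\R)$ and a cutoff $\chi(r)$, equal to $1$ near $0$ and to $0$ for $r\ge\frac12$. Put $f=\theta\chi v$. We claim that $f\in H^{1/2}_tL^2$, and that there are $y_k\to-\infty$ with
\begin{equation}\label{BC}
\limsup_{k\to\infty}\int\theta^2\big(|v_y|^2-\sigma|v|^2\big)(t,e^{y_k})\,dt\le0 .
\end{equation}

Multiplying \eqref{eq} by $2\bar v_y$ gives, for any non-radiative solution,
$$\partial_y\big(|v_y|^2-\G(v)+\Omega\big)=2\Omega-r^2\partial_t\Im(\bar vv_y).$$
Define
$$\Ham_n(y)=\int\theta^2\big(|\partial_yv_n|^2-\G_n(v_n)+\Omega_n\big)dt,\qquad j_n(y)=r^2\int(\theta^2)_t\Im(\bar v_n\partial_yv_n)\,dt,$$
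and define $\Ham,j$ in the same way for $v$, with $\G=\sigma|v|^2$. Let
$$\Q(f)=\int\omega\|\hat f(\omega)\|_2^2\,d\omega,\qquad f_n=\theta\chi v_n .$$
We have $f_n\in L^2_t\E\cap H^1_t\E^*\subset H^{1/2}_tL^2$ and $\Q(f_n)=\iint\theta^2\chi^2\Omega_n\,dt\,dy$. Therefore
\begin{equation}\label{Hn}
2\Q(f_n)+\int\chi^2j_n\,dy+\int(\chi^2)'\Ham_n\,dy=-\Ham_n(-\infty)=0 .
\end{equation}
The last equality follows from \eqref{Omega}, because $v_n$ has finite energy. By (a) and Lemma \ref{reg}, the $L^1$ norm of $j_n$ on $(y-1,y)$ is $O(e^{y/4})$ for $y<0$. So both integrals in \eqref{Hn} converge, and $\Q(f_n)$ has a finite limit.

We now show that $\lim\Q(f_n)\le\Q(f)$. We have $i\partial_tf_n+r^{-2}\partial_y^2f_n=r^{-2}g_{1,n}+g_{2,n}$, where
$$g_{1,n}=\theta\chi G_n(v_n),\qquad g_{2,n}=i\theta_t\chi v_n+\theta r^{-2}(2\chi'\partial_yv_n+\chi''v_n).$$
The sequences $f_n$ and $g_{2,n}$ converge in $L^2_tL^2$. By (b), for $0<h\le1$,
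\begin{equation}\label{lip}
\|\delta_hg_{1,n}\|_{L^2_tL^2}\le\tfrac12\|\delta_hf_n\|_{L^2_tL^2}+Ch .
\end{equation}
For $0<\tau\le1$ let
$$p_\tau(\omega)=\frac1\pi\int_0^\tau|e^{i\omega h}-1|^2\frac{dh}{h^2},\qquad\text{so that}\qquad0\le|\omega|-p_\tau(\omega)\le\frac4{\pi\tau}.$$
Let $X^2=\int p_\tau\|\hat f_n\|_2^2\,d\omega$, and let $X_+^2$ be the same integral over $\omega>0$. Lemma \ref{volt} and \eqref{lip} give
$$X_+\le\tfrac12X+e_n,\qquad e_n^2=C\tau+C\int\frac{p_\tau}{|\omega|}\|\hat g_{2,n}\|_2^2\,d\omega .$$
Hence $2X_+^2-X^2\le-\frac13X^2+8e_n^2$, which means
$$\tfrac13X^2+\Q(f_n)\le\int\operatorname{sgn}(\omega)\,(|\omega|-p_\tau)\|\hat f_n\|_2^2\,d\omega+8e_n^2 .$$
With $\tau=1$, this bounds $f_n$ in $H^{1/2}_tL^2$, so $f$ belongs to that space. Letting $n\to\infty$ and then $\tau\to0$, dominated convergence gives $\lim\Q(f_n)\le\Q(f)$.

The first equality in \eqref{Hn} also holds for $v$. Consequently $\Ham(-\infty)\le0$. Since $f\in H^{1/2}_tL^2$, the function $y\mapsto\int\theta^2\Omega\,dt$ is integrable near $-\infty$. This proves \eqref{BC}.

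{\bf Step 3. The case $\sigma\le0$.} Here $|r^\mu|=1$, and \eqref{BC} gives $q=0$. By \eqref{q}, $\hat v$ is supported at $\omega=0$. Since $v$ grows sublinearly in $t$, it is independent of $t$.

{\bf Step 4. Boundary values when $\sigma>0$.} Now $0<\mu<\frac34$. Set
$$c^r=\frac{r^\mu}{2\mu}(\mu v-v_y),\qquad d^r=\frac{r^{-\mu}}{2\mu}(\mu v+v_y).$$
By (d) and the equation, $[\partial_yc^r]_P+[r^2\partial_tc^r]_P\lesssim r_P^\mu$. Thus $c^r\to c:=-q/(2\mu)$ in $L^2_{\rm loc}(\R)$ as $r\to0$. Moreover, the mean oscillation of $c$ on any interval $I$ is $O(|I|^{\mu/2})$. By Campanato's criterion,
\begin{equation}\label{cH}
|c(t)-c(s)|\lesssim|t-s|^{\mu/2}.
\end{equation}
We use the extension kernel of \cite{CS,ST}, given by
$$m(s)=\frac{2^{1-\mu}}{\Gamma(\mu)}s^{\mu/2}K_\mu(\sqrt s)=\frac1{\Gamma(\mu)}\int_0^\infty e^{-\tau-s/(4\tau)}\tau^{\mu-1}d\tau .$$
We have $m>0$ and $m(s)=1-\kappa s^\mu+O(s)$, with $\kappa>0$. The operator $m(|D|)$ is an average of Poisson kernels. Its kernel $k$ is smooth, with $|k^{(j)}(t)|\lesssim\langle t\rangle^{-1-\mu-j}$.

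By \eqref{K} and \eqref{q}, the difference between $v$ and $\tilde v=r^{-\mu}m(r^2|D|)c$ has spectrum $\{0\}$. It grows sublinearly, so it is independent of $t$. Also $|D|\tilde v+i\tilde v_t=0$, because this function is bounded, has spectrum $\{0\}$ and has mean zero in $t$. Hence $\tilde v$ solves the same equation as $v$, and it has the same boundary value $c$. Therefore, for a constant $d_0$,
\begin{equation}\label{rep}
v=r^{-\mu}m(r^2|D|)c+d_0r^\mu,\qquad r^2|D|v=v_{yy}-\mu^2v .
\end{equation}
We show that $c$ is constant, distinguishing two cases.

{\bf Step 5. The case $d_0=0$.} By \eqref{cH} and \eqref{rep},
\begin{equation}\label{sym}
|v|\lesssim1+r^{-\mu}|c(t)|,\qquad|(r^2\partial_t)^j(\partial_y+\mu)^lv|\lesssim1\quad(j+l\ge1).
\end{equation}
We use the identity, familiar from \cite{CC},
$$\mathcal D[v]:=\frac1\pi\int_\R|\delta_hv|^2\frac{dh}{h^2}=2\Re(\bar v|D|v)-|D||v|^2 .$$
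With $\mathfrak b=\Re\big(\bar v(v_y+\mu v)\big)$, it follows from \eqref{rep} that
\begin{equation}\label{id}
r^2\mathcal D[v]+2|v_y+\mu v|^2=2\partial_y\mathfrak b-r^2|D||v|^2 .
\end{equation}
Since $2\mu\mathfrak b\ge\mu^2|v|^2-|v_y|^2$, \eqref{BC} shows that $\liminf_k\int\theta^2\mathfrak b(t,e^{y_k})dt\ge0$. Let $v_R(t,r)=v(R^2t,Rr)$, and define
$$M[v](t)=\int\chi|v|^2r\,dr,\qquad\mathcal B[v](t)=-2\int\chi'\mathfrak b\,dy-|D|M[v](t).$$
Integrate \eqref{id} against $\theta^2\chi(r/R)$ over $y>y_k$, and let $k\to\infty$. We obtain
\begin{equation}\label{NR}
\iint\theta^2\chi(r/R)\,\mathcal D[v]\,r\,dr\,dt\le\int\theta^2(t)\,\mathcal B[v_R](t/R^2)\,dt .
\end{equation}

The boundary value of $v_R$ is $c_R=R^{-\mu}c(R^2\cdot)$. It satisfies \eqref{cH} uniformly, and $c_R(0)\to0$ as $R\to\infty$. By \eqref{sym}, $M[v_R]\lesssim1+|t|^\mu$ for $R\ge1$. By \eqref{mass}, the derivatives of $M[v_R]$ are locally bounded, uniformly in $R$. Hence the right side of \eqref{NR} is bounded, and $\iint\theta^2\mathcal D[v]\,r\,dr\,dt<\infty$. In particular,
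$$\int\theta^2(t)\int_1^2\mathcal D[v_R](t/R^2,r)\,r\,dr\,dt\longrightarrow0 .$$
By Fatou's lemma, every limit of $v_R$ is independent of $t$ for $1\le r\le2$. Since $m>0$, the corresponding limit of $c_R$ is constant, hence zero. Thus $c_R\to0$ locally uniformly, and the right side of \eqref{NR} tends to zero. We conclude that $\mathcal D[v]=0$, so $v$ is independent of $t$.

{\bf Step 6. The case $d_0\ne0$.} We first check that $c\in H^{\mu/2}_{\rm loc}$. Let $\Pi_\lambda$ be a smooth dyadic projection to time frequencies $|\omega|\sim\lambda\gg1$. For $1\le\lambda r^2\le2$ we have
$$\Pi_\lambda c=r^\mu m(r^2|D|)^{-1}\Pi_\lambda v(\cdot,r),$$
and the operator on the right has a Schwartz kernel at scale $1/\lambda$. If $\theta=1$ near a compact interval $I$, averaging in $r$ gives
$$\lambda^\mu\|\Pi_\lambda c\|_{L^2(I)}^2\lesssim\lambda\|\Pi_\lambda f\|_{L^2_tL^2}^2+\lambda^{-1}.$$
The right side is summable over dyadic $\lambda$ by Step 2.

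It follows from \eqref{rep} that, as $r\to0$,
$$c^r\to c\ \text{ in }H^{\mu/2}_{\rm loc},\qquad d^r\to d:=d_0-\kappa|D|^\mu c\ \text{ in }H^{-\mu/2}_{\rm loc}.$$
Indeed, Plancherel's theorem handles a compactly supported piece of $c$, and the bounds on $k$ handle the distant piece. Now
$$4\mu^2\,\overline{c^r}d^r=\mu^2|v|^2-|v_y|^2+2i\mu\Im(\bar vv_y).$$
By \eqref{mass} and \eqref{BC}, the distribution $\bar cd$ is a nonnegative measure.

Choose a unit complex number $\zeta$ with $\Re(\bar\zeta d_0)<0$, and put $g=\Re(\bar\zeta c)$. On the open set $\{g>0\}$ we have
$$\Re(\bar\zeta d)=g|c|^{-2}\,\bar cd\ge0 .$$
The multiplication is legitimate because $H^{\mu/2}_{\rm loc}\cap C$ is an algebra, stable under smooth functions. Hence
$$\kappa|D|^\mu g\le\Re(\bar\zeta d_0)<0\qquad\text{on }\{g>0\}.$$
Suppose that $g$ is positive somewhere. For a fine mollification $\tilde g$ of $g$ and small $\epsilon>0$, the function $\tilde g-\epsilon\langle t\rangle^{3\mu/4}$ attains its maximum at a point where the inequality above holds for $\tilde g$; here we use \eqref{cH}. At that point $|D|^\mu\tilde g\ge-C\epsilon$, which is a contradiction.

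So $\Re(\bar\zeta c)\le0$ for all such $\zeta$, and therefore $c/d_0$ is real. Its spectrum is then symmetric, so it is contained in $\{0\}$ by \eqref{q}. By \eqref{cH}, $c$ is constant.

{\bf Step 7. Conclusion.} In all cases $v$ is independent of $t$, so $v_{yy}=\sigma v$. The quantity $|v_y|^2-\sigma|v|^2$ is constant, and it is nonpositive by \eqref{BC}. If $v\not\equiv0$, then $\sigma\ge0$ and $v$ has no zeros. By \eqref{mass}, its phase is constant.
\end{proof}

\section{Amplitude bound and rigidity}\label{S6}

\subsection{A universal bound on the amplitude}
\begin{lemma}\label{noamp}
There is an absolute constant $\alpha_1\in(0,\frac1{100}]$ such that, for $\alpha\le\alpha_1$ and $A=\nu^2+\frac18$, no non-radiative solution satisfies
\begin{equation}\label{amp}
|v|\le1\ \text{ on }\{r\le\tfrac12\},\qquad|v(P_0)|\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
We claim that \eqref{amp} and $\alpha\le\frac1{100}$ imply
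\begin{equation}\label{growth}
M:=\sup_\HH\frac{|v|}{\max(1,r)}\le C,
\end{equation}
with $C$ absolute. Granting this, suppose that there are solutions as in the statement with $\alpha_n\to0$. They satisfy the hypotheses of Proposition \ref{limit} with $\sigma=-\frac18$. So they tend to zero, which contradicts \eqref{amp}.

To prove \eqref{growth}, assume $M>2$. Lemma \ref{reg}(ii) applies with $\mathfrak a=M\max(1,r)$ and $B=\mathfrak a^\alpha$. Choose $P$ with $|v(P)|\ge\mathfrak a(P)/2$, so that $r_P>\frac12$. Put $R=\max(1,r_P)$ and $X=MR$. By the H\"older bound, $|v|\ge X/4$ on a portion $\gtrsim X^{-16\alpha}$ of $Q_P$. Thus
\begin{equation}\label{g1}
\iint_{Q_P}|v|^2\,dt\,dy\gtrsim R^2X^{2-16\alpha}.
\end{equation}
Let $\Sigma(t)=\int_{1/8\le r\le1/4}(|v_y|^2+|v|^2)\,dy$. By \eqref{Omega}, \eqref{amp} and Lemma \ref{reg},
\begin{equation}\label{g2}
\int_s^{s+1}\Sigma(t)\,dt\lesssim M^{1+4\alpha}\qquad(s\in\R).
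\end{equation}

For a small absolute $\epsilon>0$ let
$$\Psi=r^{-3/2}\big(1+(r/R)^\epsilon\big)^{-6/\epsilon},\qquad\beta=-\Psi'/\Psi\in[\tfrac32,\tfrac{15}2].$$
Then $\beta',\beta''=O(\epsilon)$. Apply \eqref{virial} with $\psi=-\zeta^2\Psi$, where $\zeta$ is a cutoff equal to $0$ for $r\le\frac18$ and to $1$ for $r\ge\frac14$. The contribution of $|v|^{\alpha+2}$ on $r\ge\frac14$ is nonnegative. With $I(t)=\int\phi|v|^2r\,dr\ge0$ and $z=\zeta v$, we get
$$I''\ge\int\Psi\Big[4(\beta-1)|z_y|^2+(2\beta^2-\beta^3-4\nu^2-C\epsilon)|z|^2\Big]dy-C\Sigma .$$
Expanding $\int\Psi(\beta-1)|z_y-\frac\beta2z|^2dy\ge0$, we see that the integral is at least
$$\int\Psi(\beta^2-4\nu^2-C\epsilon)|z|^2dy .$$
Since $\beta^2-4\nu^2\ge\frac14$, we may fix $\epsilon$ so that
$$I''\ge\frac18\int_{r\ge1/4}\Psi|v|^2dy-C\Sigma,\qquad0\le I\lesssim R^{5/2}X^2 .$$
Test this against a bump function on an interval of length $LR^2$ around $t_P$, with $L\ge1$. By \eqref{g1} and \eqref{g2},
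$$X^{2-16\alpha}\lesssim LR^{3/2}M^{1+4\alpha}+X^2/L\le LX^{3/2}+X^2/L .$$
The choice $L=X^{1/4}$ gives $X^{2-16\alpha}\lesssim X^{7/4}$. Hence $X\le C$.
\end{proof}

\begin{proposition}\label{ampl}
Let $\alpha\le\alpha_1$, and let $v$ be a solution with $A=1$ which is bounded in $\E$ on $[0,T_+)$. For $t$ near $T_+$ and $r\le\ell(t)$, we have $|v(t,r)|^\alpha<\nu^2+\frac18$.
\end{proposition}

\begin{proof}
Let $\delta^\alpha=\nu^2+\frac18$. Suppose that $|v(t_n,r_n)|\ge\delta$, with $t_n\to T_+$ and $r_n\le\ell(t_n)$. By \eqref{exteq}, $r_n/\ell(t_n)\to0$. Choose $L_n\to\infty$ with $L_nr_n^2=o(\ell(t_n)^2)$.

We select points as in the doubling lemma of \cite{PQS}. If $|v(t',r')|\ge\delta$ for some $r'\le r_n/2$ and $|t'-t_n|\le L_nr_n^2$, replace $(t_n,r_n)$ by $(t',r')$, and repeat. The total displacement in time is $o(\ell(t_n)^2)$. The process stops, because $v(t,r)\to0$ as $r\to0$, uniformly on compact time intervals.

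By Lemma \ref{profile}, a subsequence of $\delta^{-1}v(t_n+r_n^2t,r_nr)$ converges to a non-radiative solution with $A=\nu^2+\frac18$ which satisfies \eqref{amp}. This contradicts Lemma \ref{noamp}.
\end{proof}

\subsection{Rigidity}
\begin{theorem}\label{rigid}
There is an absolute constant $\epsilon_0>0$ such that a non-radiative solution is independent of $t$ in each of the following cases:
\begin{itemize}
\item[(i)] $\alpha\le\epsilon_0$, and all values of $v$ satisfy \eqref{disc};
\item[(ii)] $\nu^2+(1+\alpha)A\sup|v|^\alpha\le\epsilon_0$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose not, and let $v_n$ be non-stationary solutions satisfying (i), or (ii), with $\epsilon_0=1/n$. We may assume that $G_n$ is $\frac12$-Lipschitz on a disc containing the range of $v_n$. By Lemma \ref{reg}(i), after multiplying by constants, scaling and translating, we have
\begin{equation}\label{norm}
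[r^2\partial_tv_n]_P+[r^2\partial_t\partial_yv_n]_P\lesssim1\ \text{ for all }P,\qquad[\partial_tv_n]_{P_0}\gtrsim1 .
\end{equation}
By the Aubin--Lions lemma, we may assume that $\partial_tv_n\to Z\not\equiv0$ in $L^2_{\rm loc}$.

{\bf Step 1. Growth bounds.} Let $z$ satisfy $|z_{yy}|\le\frac12|z|+F$, where $F$, $r^2z_t$ and $r^2z_{ty}$ have bounded box averages. We claim that
\begin{equation}\label{gron}
|z|\lesssim\big(1+[z]_{P_0}+[z_y]_{P_0}\big)e^{3\varrho/4}.
\end{equation}
Fix $t_1$. Let $z_0(y)$ and $z_1(y)$ be smooth averages of $z$ and $z_y$ over $|t-t_1|\le r^2$. Then
$$z_0'=z_1+O(1),\qquad|z_1'|\le\tfrac12|z_0|+O(1),$$
where the errors are bounded in $L^1$ on unit intervals of $y$. By Gronwall's lemma, $1+|z_0|+|z_1|$ grows at most at the exponential rate $1/\sqrt2<\frac34$, in both directions. A horizontal move of length $r^2$ at height $r$ changes the averages by $O(1)$. Any point $(t,r)$ is reached from $P_0$ by going up to the height $\max(1,r,\sqrt{|t|})$, making one such move, and going down. This path has length $\varrho+O(1)$. Since $z-z_0=O(1)$ on the corresponding boxes, \eqref{gron} follows.

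Put $\Lambda_n=1+[v_n]_{P_0}+[\partial_yv_n]_{P_0}$. Applying \eqref{gron} to $v_n$, and to $\delta_hv_n$ with $0<h\le1$, we obtain
\begin{equation}\label{gr2}
|v_n|\lesssim\Lambda_ne^{3\varrho/4},\qquad|\delta_hv_n|\lesssim e^{3\varrho/4}.
\end{equation}

{\bf Step 2. The limit of $v_n/\Lambda_n$.} By Lemma \ref{reg}, a subsequence of $v_n/\Lambda_n$ converges in $H^1_{\rm loc}$ and locally uniformly to some $\varphi$. Either $\Lambda_n$ is bounded along a subsequence, and then $\varphi_t\not\equiv0$, or $\Lambda_n\to\infty$, and then $[\varphi]_{P_0}+[\varphi_y]_{P_0}=1$. In both cases $\varphi\not\equiv0$.

In case (i), it follows from \eqref{disc} that $A_n\Lambda_n^{\alpha_n}$ is bounded. We may then assume that $\nu_n^2-A_n\Lambda_n^{\alpha_n}\to\sigma\le\frac12$. In case (ii) we put $\sigma=0$. Proposition \ref{limit} applies to $v_n/\Lambda_n$. Hence $\varphi$ is independent of $t$, so $\Lambda_n\to\infty$. Moreover $\sigma=\mu^2\ge0$ and, after a constant phase rotation, $\varphi>0$ and $\varphi_{yy}=\sigma\varphi$.

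{\bf Step 3. Linearization.} Choose $h\in(0,1]$ such that
$$z:=\lim_n\delta_hv_n=\int_0^hZ(\cdot+s)\,ds\not\equiv0 .$$
Since $\varphi$ does not vanish, $G_n'\to\sigma$ on the segments joining $v_n$ and $v_n(\cdot+h)$, locally uniformly on $\HH$. Thus $ir^2z_t+z_{yy}=\sigma z$. Also $|z|\lesssim e^{3\varrho/4}$, and $[z]_P\lesssim r_P^{-2}$ for $r_P\ge1$. Both conclusions of Lemma \ref{spec} therefore hold for $z$.

The tempered distribution
$$q(t)=\varphi z_y-\varphi_yz+i\partial_t\int_0^r\varphi z\,s\,ds$$
does not depend on $r$. Apply $\Lambda_n^{-1}\delta_h$ to \eqref{mass} and pass to the limit, using \eqref{gr2} near the origin. This gives $\Im q=0$. Since $\hat q=0$ on $\omega>0$, we also have $\hat q=0$ on $\omega<0$. On the other hand, letting $r\to\infty$ in the definition of $q$ and using \eqref{K}, we find
$$\hat q(\omega)=\omega\,\mathbf a(\omega)\int_0^\infty\varphi(s)K_\mu(\sqrt{|\omega|}s)\,s\,ds\qquad(\omega<0).$$
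The integral is positive, so $\mathbf a=0$. Hence $z$ has spectrum $\{0\}$, and it is independent of $t$ by its sublinear growth. Finally, a solution of $z_{yy}=\sigma z$ which is $O(r^{-2})$ at infinity vanishes. This is a contradiction.
\end{proof}

\section{Soliton resolution}\label{S7}

\begin{proof}[\bf Proof of Theorems \ref{main} and \ref{main2}]
Let $\alpha_0=\min(\alpha_1,\epsilon_0)$. In the setting of Theorem \ref{main}, Proposition \ref{ampl} shows that all limits in Lemma \ref{profile} satisfy \eqref{disc}. In the setting of Theorem \ref{main2}, \eqref{w} gives $\|w\|_\E^2=C(\alpha)\nu^{1+4/\alpha}$. Hence $\sup|v|^\alpha\le C(\alpha,K)\nu^2$, and Theorem \ref{rigid}(ii) applies if $\nu$ is small.

In both cases, every limit in Lemma \ref{profile} is a solution of $v_{yy}=G(v)$ in $H^1(\R_y)$. Such a solution has $\Im(\bar vv_y)=0$ and $|v_y|^2=\G(v)$. It is therefore either zero or of the form $e^{i\gamma}w(\cdot/\lambda)$.

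{\bf Step 1. Decomposition along sequences.} Below, $\|\cdot\|_{\alpha+2}$ is the norm of $L^{\alpha+2}(dy)$. Let $\varsigma=\|w\|_\E^2=\|w\|_{\alpha+2}^{\alpha+2}$. Given $t_n\to T_+$, we apply to $\eps(t_n)$ the profile decomposition in $H^1(\R)$; see \cite{HK}. It writes a subsequence as a sum of translates of weak limits, with diverging relative positions, plus a remainder which is small in $L^{\alpha+2}$. The quantities $\|\cdot\|_\E^2$ and $\|\cdot\|_{\alpha+2}^{\alpha+2}$ decouple.

By \eqref{exteq}, each nonzero profile lives at a scale $o(\ell(t_n))$, and $v_L$ is negligible at that scale. So each nonzero profile is a bubble, and there are finitely many of them. Along a subsequence,
\begin{equation}\label{dec}
\eps(t_n)=\sum_{j=1}^Je^{i\gamma_j}w(\cdot/\lambda_{j,n})+g_n,\qquad\lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll\ell(t_n),
\end{equation}
with $\|g_n\|_{\alpha+2}\to0$ and
\begin{equation}\label{pyth}
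\|\eps(t_n)\|_{\alpha+2}^{\alpha+2}\to J\varsigma,\qquad\|\eps(t_n)\|_\E^2=J\varsigma+\|g_n\|_\E^2+o(1).
\end{equation}
The continuous function $t\mapsto\|\eps(t)\|_{\alpha+2}^{\alpha+2}$ can only accumulate at multiples of $\varsigma$. It therefore converges, and $J$ does not depend on the sequence.

{\bf Step 2. Strong convergence.} By \eqref{exteq}, $E(v)=E(\eps(t))+E(v_L(t))+o(1)$, and $E(v_L(t))$ has a limit. Hence $E(\eps(t))$ converges, and so does
$$\mathcal K(t)=\|\eps(t)\|_\E^2-\|\eps(t)\|_{\alpha+2}^{\alpha+2}.$$
By \eqref{pyth}, $\lim\mathcal K(t)=\lim\|g_n\|_\E^2$ in every decomposition \eqref{dec}. We show that this limit is zero by a virial argument, in the spirit of \cite{JK}.

For $\tau$ near $T_+$, use \eqref{virial} with $\psi=\chi(r/\ell(\tau))$, where $\chi$ is a cutoff equal to $1$ near $0$. Average it against a bump function of mass one supported in $|t-\tau|\le\ell(\tau)^2/2$. By \eqref{exteq}, the right side gives $4\lim\mathcal K+o(1)$ as $\tau\to T_+$. After two integrations by parts in time, the left side is bounded by
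$$C\ell(\tau)^{-2}\sup_{|t-\tau|\le\ell(\tau)^2/2}\int_{r\le C\ell(\tau)}|v(t,r)|^2r\,dr .$$
This tends to zero, because $v$ is bounded and tends to zero uniformly on $\{c\ell\le r\le C\ell\}$ for every $c>0$. Thus $g_n\to0$ in $\E$.

Since the sequence $t_n$ was arbitrary, we have, with the convention $\lambda_{J+1}=\ell(t)$,
$$\lim_{t\to T_+}\ \inf_{\gamma_j,\lambda_j}\Big(\Big\|\eps(t)-\sum_{j=1}^Je^{i\gamma_j}w(\cdot/\lambda_j)\Big\|_\E+\sum_{j=1}^J\frac{\lambda_j}{\lambda_{j+1}}\Big)=0 .$$
Choosing almost optimal parameters at each time and returning to $u$, we obtain \eqref{res}.
\end{proof}

\end{document}
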